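# Ricci flows which terminate in or near cones, without curvature assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kotschwar proved that a complete Ricci flow which converges to a cone on an end, and has uniform quadratic curvature decay there, is a gradient shrinking soliton. We remove the curvature hypothesis entirely. We also show that, for a flow on $[-T,0)$, self-similarity is already forced when the terminal metric is within $O(e^{-ar^2})$ of a cone for some $a>1/(4T)$. The constant $1/(4T)$ is sharp. Along the way we prove backward pseudolocality for arbitrary complete Ricci flows.

## 1. Introduction

Manifolds are connected, and $n=\dim M\ge2$. A Ricci flow is *complete* if it is smooth and each time slice is complete; no curvature bound is implied. Let $(\Sigma,g_\Sigma)$ be closed of dimension $n-1$, and put
$$V=(r_0,\infty)\times\Sigma,\qquad \hat g=dr^2+r^2g_\Sigma .$$

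We call a Ricci flow a *shrinker on* an interval $I\subset(-\infty,0)$ if some time-independent vector field $X$ satisfies
$$\nabla X=g+2t\,\mathrm{Rc}\qquad(t\in I).\tag{1}$$
The Ricci identity then gives $\mathrm{Rc}(X)=-t\nabla R$. Hence $X=2|t|\nabla f$ with $f=|X|^2/(4|t|)+|t|R$, and (1) is the gradient soliton equation $\mathrm{Rc}+\nabla^2f=g/(2|t|)$. If the flow is complete, so is $X$ [Z]. In that case $g(t)=(t/t_0)\Phi^*g(t_0)$, where $\Phi$ is the flow of $X$ for time $-\frac12\log(t/t_0)$.

To my knowledge, the best previous result is the following theorem, which builds on [KW].

**Theorem (Kotschwar [K3, Theorem 1.1]).** *Let $g(t)$, $t\in[-1,0)$, be a complete Ricci flow which converges locally smoothly to $\hat g$ on an end $V$ as $t\nearrow0$. Assume $|\mathrm{Rm}|\le Kr^{-2}$ on $V\times[-1,0)$. Then $g(t)$ is a shrinker on $[-1,0)$, with $X=r\partial_r$ on $V$.*

We remove the curvature assumption and weaken the terminal condition to
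$$|\hat\nabla^k(g(0)-\hat g)|=O(e^{-ar^2})\quad\text{as }r\to\infty,\text{ for each }k\ge0.\tag{$G_a$}$$

**Theorem 1.** *Let $g(t)$, $t\in[-T,0)$, be any complete Ricci flow on $M$. Suppose that, on an open subset identified with $V$, it converges locally smoothly to a metric $g(0)$ as $t\nearrow0$.*

*(a) If $g(0)=\hat g$, then $g(t)$ is a shrinker on $[-T,0)$, with $X=r\partial_r$ on $V$.*

*(b) If $(G_a)$ holds for some $a>1/(4T)$, then $g(t)$ is a shrinker on $[-T,-1/(4a)]$. If in addition $M$ has only one end, or $g(-T)$ has bounded curvature, then it is a shrinker on all of $[-T,0)$.*

*(c) There is a complete flow of bounded curvature on $\mathbb R^n\times[-T,0]$ which satisfies $(G_a)$ for every $a<1/(4T)$ and is not a shrinker.*

We do not decide the endpoint case $a=1/(4T)$. Theorem 1 rests on the next two results. Write $\mathcal Q(x,t;\sigma)=\bar B_t(x,\sigma)\times[t-\sigma^2,t]$.

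**Theorem 2 (backward pseudolocality).** *Given $n$ and $v>0$, there is $\epsilon>0$ with the following property. Suppose a complete Ricci flow on $[t-\rho^2,t]$ satisfies, at time $t$,*
$$|\mathrm{Rm}|\le\rho^{-2}\text{ on }B_t(x,\rho),\qquad \operatorname{vol}B_t(x,\rho)\ge v\rho^n .$$
*Then $|\mathrm{Rm}|\le(\epsilon\rho)^{-2}$ on $\mathcal Q(x,t;\epsilon\rho)$.*

**Theorem 3.** *Let $g(t)$, $t\in(-T,0]$, be a Ricci flow on $V$ whose curvature is bounded on $V\times[t_1,0]$ for each $t_1>-T$. Assume $(G_a)$ with $a>1/(4T)$. Then for each compact interval $I\subset(-T,-1/(4a))$, the restriction of $g(t)$ to some $\{r>r_I\}$ is a shrinker on $I$, with $|X-r\partial_r|\to0$ as $r\to\infty$.*

**Related work and credit.** Theorem 2 is due to Bamler [B2] on closed manifolds. He and Yan [HY] reproved it there by estimating the time derivative of the Nash entropy, and we use that strategy. Huang and Peng [HP1, HP2] proved entropy monotonicity, *forward* pseudolocality and strong uniqueness without curvature bounds on the flow. Lemma 4(b) uses the same duality as their energy estimate. Lemmas 4–6 extend estimates of Hein–Naber [HN], Bamler [B1] and [HY] to all complete flows. The Fisher information identities in Lemma 6 are studied in [CK].

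The convexity behind Theorem 3 comes from the work of Escauriaza, Kenig, Ponce and Vega on the scalar heat equation [E1, E2]. The use of PDE–ODE systems comes from [K1]. To reach the sharp constant we use a gauge in which the ODE runs in the radial direction rather than in time.

We use Shi's estimates and Hamilton's compactness theorem freely. We also use Chen's bound $R\ge-n/(2(t-t_0))$, valid for every complete flow starting at time $t_0$ [Ch].

## 2. Entropy on complete flows

In this section $g$ is a complete flow on a compact time interval, $R\ge-\Lambda$ with $\Lambda\ge0$, and $\Box=\partial_t-\Delta$.

Fix $o\in M$. The sets $\{(x,t):d_t(o,x)\le A\}$ are compact, because $\bar B_t(o,A)\subset B_{t_0}(o,A+1)$ for $t$ near $t_0$. By [P, Lemma 8.3(a)], $\Box d_t(o,\cdot)$ is bounded below outside a small ball about $o$. So functions of $d_t(o,\cdot)/A$ give compactly supported Lipschitz cutoffs $\eta=\eta_A\nearrow1$ with
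$$|\nabla\eta|\le C/A,\qquad \Box\eta\le C/A.\tag{2}$$
The second inequality holds in the barrier and distributional senses, and $C$ depends on the flow.

Let $K=K(x,t;y,s)$ be the minimal heat kernel, the increasing limit of Dirichlet kernels. Put $\tau=t-s$. Then $d\nu=K\,dg_s(y)$ is a probability measure ([KP]; see also [HP1, Lemma 2.3]). Comparison with the Dirichlet kernels gives
$$\int Z(\cdot,s)\,d\nu\le Z(x,t)\quad\text{if $Z$ is smooth, bounded below, and }\Box Z\ge0.\tag{3}$$
Also $\int K\,dg_t(x)\le e^{\Lambda\tau}$. The local mean value inequality in $(x,t)$ therefore shows that $K(x,t;\cdot,s)$ is bounded.

In this section $f=-\log K$, regarded as a function of $y$, and $\|\cdot\|_\nu$ is the $L^2(\nu)$ norm.

**Lemma 4.** *For $\phi\in C_c^\infty(M)$ and a unit vector $e\in T_xM$:*

*(a)* $\ 2\tau\big(\int\phi\,\nabla_eK\,dg_s\big)^2\le\operatorname{Var}_\nu\phi\le2\tau\|\nabla\phi\|_\nu^2$;

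*(b)* $\ \int(R+|\nabla f|^2)\,d\nu\le n/(2\tau)$;

*(c)* $\ \big|\int\phi\,(\Delta_xK-\Delta_yK)\,dg_s\big|\le(R(x,t)+\Lambda)^{1/2}\|\nabla\phi\|_\nu$.

*Proof.* Let $F(\cdot,t')$, $t'\in[s,t]$, be the bounded heat solution obtained from $\phi$ by integrating against the kernel. We have
$$\Box F^2=-2|\nabla F|^2,\quad \Box|\nabla F|^2=-2|\nabla^2F|^2,\quad \Box\Delta F=2\langle\mathrm{Rc},\nabla^2F\rangle,\quad \Box R=2|\mathrm{Rc}|^2 .$$
By (2), $\Box(\eta^2|\nabla F|^2)\le C|\nabla F|^2$ with $C$ independent of $A\ge1$. The maximum principle for $\eta^2|\nabla F|^2+CF^2$ shows that $|\nabla F|$ is bounded. Now (a) follows by applying (3) to
$$-F^2-2(t'-s)|\nabla F|^2\qquad\text{and}\qquad F^2-2(t-t')|\nabla F|^2 .$$

Next let $J=R+2\Delta F-2|\nabla F|^2$. Then
$$\Box J=2|\mathrm{Rc}+\nabla^2F|^2+2|\nabla^2F|^2\ge\tfrac1n(J+2|\nabla F|^2)^2 .$$
So $\Box J\ge J^2/(4n)$ wherever $J\le-4\sup|\nabla F|^2$. If $\eta^2J$ has a negative minimum at such a point with $t'>s$, then at that point
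$$0\ge\eta^2J^2/(4n)+J(\Box\eta^2+8|\nabla\eta|^2),$$
and hence $\eta^2J\ge-C$. Since $J(\cdot,s)$ is bounded below, it follows that $R+2\Delta F$ is bounded below. The same holds for every constant multiple of $F$.

Consequently, for any positive affine function $\alpha(t')$, the function $Z=\alpha^2R+2\alpha\Delta F-|\nabla F|^2$ is bounded below. It satisfies
$$\Box Z=2\big|\alpha\mathrm{Rc}+\nabla^2F+\tfrac{\dot\alpha}2g\big|^2-\tfrac n2\dot\alpha^2 .$$
For $\alpha=1$, (3) gives
$$2\int\Delta\phi\,d\nu-2\Delta F(x,t)\le R(x,t)+\Lambda+\|\nabla\phi\|_\nu^2 .$$
Optimizing over real multiples of $\phi$ proves (c).

Now take $\alpha=t-t'+\delta$, let $\delta\to0$, and replace $\phi$ by $\tau\phi$. This gives
$$\int\big(R+2\langle\nabla\phi,\nabla f\rangle-|\nabla\phi|^2\big)\,d\nu\le\frac n{2\tau}.$$
In particular $R\in L^1(\nu)$. By approximation we may take $\phi=\eta^2\min(f-L,0)$. On $\{f<L\}$,
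$$2\langle\nabla\phi,\nabla f\rangle-|\nabla\phi|^2\ge\eta^2|\nabla f|^2-4(f-L)^2|\nabla\eta|^2 .$$
As $f$ is bounded below, letting $A\to\infty$ and then $L\to\infty$ proves (b). ∎

By duality, (a) gives $\|\nabla_e\log K\|_\nu^2\le1/(2\tau)$, and its first inequality extends to all $\phi\in L^2(\nu)$. By cutoff and truncation, its second inequality extends to all smooth $\phi$ with $\|\nabla\phi\|_\nu<\infty$. Thus $f\in L^2(\nu)$, and
$$\|\nabla f\|_\nu^2\le\frac{n+2}{2\tau},\qquad\operatorname{Var}_\nu f\le n+2\qquad\text{if }\Lambda\tau\le1.\tag{4}$$
In particular the Nash entropy
$$\mathcal N_{x,t}(\tau)=H-\tfrac n2\log(4\pi e\tau),\qquad H=\int f\,d\nu,$$
is finite.

**Lemma 5.** *For $\Lambda\tau\le1$ the following hold, with $C=C(n)$.*

*(i) $\mathcal N_{x,t}(\tau)$ is $C\tau^{-1/2}$-Lipschitz in $x$.*

*(ii) It is nonincreasing in $\tau$.*

*(iii) For fixed $x$ and $\tau$ it is locally Lipschitz in $t$, and*
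$$-\frac C\tau-C\sqrt{\frac{R(x,t)+\Lambda}\tau}\le\partial_t\mathcal N_{x,t}(\tau)\le\Lambda+C\sqrt{\frac{R(x,t)+\Lambda}\tau}.$$

*(iv) If such flows on $[-\tau,0]$, pointed at $x_i$, converge smoothly to static $\mathbb R^n$, then $\mathcal N_{x_i,0}(\tau)\to0$.*

By rescaling, (iv) shows that $\mathcal N_{x,t}(\tau)\to0$ as $\tau\to0$, locally uniformly in $x$. Hence $\mathcal N\le0$.

*Proof.* Put $\chi(f)=L\tanh(f/L)$, $H_L=\int\chi(f)\,d\nu$, and $\beta_\pm(K)=K(\chi(f)\pm L)$. Then $\pm\beta_\pm\ge0$. Moreover $\beta_\pm'(K)=\chi(f)-\chi'(f)\pm L$ is a bounded $(1+1/L)$-Lipschitz function of $f$.

(i) Integrate $\beta_+'(K)\nabla_{\dot\gamma}K$ along a path $\gamma$ and over $y$. Fubini's theorem applies because $\int|\nabla_eK|\,dg_s\le(2\tau)^{-1/2}$. Lemma 4(a) and (4) bound the Lipschitz constant of $H_L$. Let $L\to\infty$.

(ii), (iii) Let $t$ depend on $s$ with $dt/ds=\kappa\in\{0,1\}$, and put $q=\kappa\Delta_xK-\Delta_yK$. Then $|\int q\phi\,dg_s|\le Q\|\nabla\phi\|_\nu$, where $Q=\|\nabla f\|_\nu$ if $\kappa=0$, and $Q=(R(x,t)+\Lambda)^{1/2}$ if $\kappa=1$. We compute
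$$\frac d{ds}\int\eta\beta_\pm\,dg_s=\int q\,\eta\beta'_\pm\,dg_s-\int\eta R\chi'(f)\,d\nu+\int\beta_\pm\partial_s\eta\,dg_s .$$
By (2), integration by parts and Lemma 4(b), we have $\pm\int\beta_\pm\partial_s\eta\,dg_s\le C_L/A$ on compact $s$-intervals. Also
$$\|\nabla(\eta\beta_\pm')\|_\nu\le(1+1/L)\|\nabla f\|_\nu+C_L/A .$$
Integrate in $s$, let $A\to\infty$, and then let $L\to\infty$. The two signs together give
$$\Big|H(s_2)-H(s_1)+\int_{s_1}^{s_2}\!\!\int R\,d\nu\,ds\Big|\le\int_{s_1}^{s_2}Q\|\nabla f\|_\nu\,ds .$$
With Lemma 4(b) and (4), the case $\kappa=0$ gives (ii) and the case $\kappa=1$ gives (iii).

(iv) The Dirichlet kernels of large balls converge. So $\liminf K_i\ge G$ locally uniformly, where $G$ is the Euclidean kernel. All these kernels have mass one. Hence $K_i\to G$ in $L^1_{\rm loc}$ and no mass escapes. Thus the law of $f_i$ under $\nu_i$ converges weakly to the law of $-\log G$ under $G\,dy$. The variances are bounded by (4), so the means converge too. ∎

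## 3. Backward pseudolocality

**Lemma 6.** *There is $\epsilon_0(n)>0$ with the following property. If a complete flow on $[t-2\tau,t]$ has $R\ge-1/\tau$ and $\mathcal N_{x,t}(\tau)\ge-\epsilon_0$, then $|\mathrm{Rm}|\le\epsilon_0^{-2}\tau^{-1}$ on $\mathcal Q(x,t;\epsilon_0\sqrt\tau)$.*

*Proof.* Take $\tau=1$ and suppose the statement fails for a small $\epsilon$. Constants depend only on $n$. Write $\mathcal N(z)=\mathcal N_z(1)$. By Lemma 5(i) and (iii), for $\sigma\le\epsilon$,
$$|\mathrm{Rm}|\le4\sigma^{-2}\text{ on }\mathcal Q(z;\sigma)\quad\Longrightarrow\quad\mathcal N\ge\mathcal N(z)-C\sigma\text{ on }\mathcal Q(z;\sigma).\tag{5}$$

*Point selection.* Enlarge $\mathcal Q(x,t;\sigma)$ from $\sigma=0$ until it first contains a point $z_0$ with $|\mathrm{Rm}|\ge\epsilon^{-2}$. Given $z_k=(x_k,t_k)$, put $\rho_k=|\mathrm{Rm}|(z_k)^{-1/2}$. Stop if $|\mathrm{Rm}|\le4\rho_k^{-2}$ on $\mathcal Q(z_k;\rho_k)$. Otherwise let $\sigma_k<\rho_k$ be the first radius for which $\mathcal Q(z_k;\sigma_k)$ contains a point $z_{k+1}$ with $|\mathrm{Rm}|=4\rho_k^{-2}$. Then $\rho_k\le2^{-k}\epsilon$, and (5) gives $\mathcal N(z_k)\ge-C\epsilon$.

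Suppose the process never stops. For large $k$ and times in $[t_{k+1},t_k]$, we have $\mathrm{Rc}\le C\sigma_k^{-2}$ on the balls of radius $c\sigma_k$ about $x_k$ and about $o$. By [P, Lemma 8.3(b)],
$$d_{t_{k+1}}(o,x_{k+1})\le d_{t_k}(o,x_k)+C\sigma_k .$$
So the $z_k$ stay in a compact set, which contradicts $|\mathrm{Rm}|(z_k)\to\infty$.

Rescale and translate so that the last point is $(\bar x,0)$, with $|\mathrm{Rm}|(\bar x,0)=1$ and $|\mathrm{Rm}|\le4$ on $\mathcal Q(\bar x,0;1)$. From now on let $s=-2$ and $\tau=t+2$. By (5) and Lemma 5(ii),
$$-C\epsilon\le N(x,t):=\mathcal N_{x,t}(\tau)\le0\quad\text{on }\mathcal Q(\bar x,0;1).$$
Pull back the variable $x$ by the time-zero exponential map at $\bar x$. On a Euclidean cylinder $U=B^n(c)\times(-c^2,0)$, the metrics are uniformly equivalent to the Euclidean metric, have uniformly bounded derivatives, and satisfy $|\mathrm{Rm}|\ge\frac12$.

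*Small entropy forces small curvature.* All derivatives now act on $(x,t)$, and $dy=dg_s(y)$. Put
$$\ell=\log K,\quad B=\nabla^2\ell+\frac g{2\tau},\quad \mathcal I=\int K\,\nabla\ell\otimes\nabla\ell\,dy,\quad D=\frac n{2\tau}-\operatorname{tr}\mathcal I .$$
By Lemma 4(a), $\mathcal I\le g/(2\tau)$. Hence $D\ge0$ and $\mathcal I\ge(\frac1{2\tau}-D)g$. For each $y$,
$$\Box(K\ell)=-K|\nabla\ell|^2,\qquad \Box\big(\tfrac n2\tau K-\tau^2K|\nabla\ell|^2\big)+2\tau\Delta K=2\tau^2K|B|^2 .$$
Test these against nonnegative functions in $C_c^\infty(U)$, and then integrate in $y$. This is legitimate because $\int K(|\ell|+|\nabla\ell|^2)\,dy$ is bounded on $U$. We obtain, in distributions,
$$\Box N=-D,\qquad\Box(\tau^2D)=2\tau^2\int K|B|^2dy .$$
Since $|N|\le C\epsilon$, on a fixed smaller cylinder $U'$ we get
$$\int_{U'}D+\int_{U'}\int K|B|^2dy\le C\epsilon.\tag{6}$$

Fix a cutoff $0\le\zeta\le1$ supported in $U'$ and equal to one on a smaller cylinder. Integrating $\zeta^4|\nabla\ell|^2\langle\nabla\ell,\nabla K\rangle$ by parts and using Young's inequality gives, for each $y$,
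$$\int_{U'}\zeta^4K|\nabla\ell|^4\le C\int_{U'}K(1+|B|^2).$$
Next, $\nabla_iB_{jk}-\nabla_jB_{ik}=R_{ijkl}\nabla_l\ell$. Multiply this by $\zeta^4R_{ijkm}\nabla_mK$ and integrate by parts. Since $\nabla^2K=K(B-g/(2\tau)+\nabla\ell\otimes\nabla\ell)$, we find
$$\int_{U'}\zeta^4K\,|R_{ijkl}\nabla_l\ell|^2\le C\int_{U'}K|B|\big(1+|B|+\zeta^2|\nabla\ell|^2\big).$$
Integrate in $y$. The Cauchy–Schwarz inequality and (6) give $\int_{U'}\zeta^4R_{ijkl}R_{ijkm}\mathcal I_{lm}\le C\sqrt\epsilon$. The lower bound for $\mathcal I$ and (6) then give $\int_{U'}\zeta^4|\mathrm{Rm}|^2\le C\sqrt\epsilon$. For small $\epsilon$ this contradicts $|\mathrm{Rm}|\ge\frac12$. ∎

**Proof of Theorem 2.** Take $t=0$ and $\rho=1$. Then $R\ge-n$ on $[-\frac12,0]$. Define
$$\varrho(y)=\sup\{\sigma\le1/(2n):\mathcal N_{y,0}(\sigma^2)\ge-\epsilon_0/2\}.$$
This function is locally bounded away from zero. By Lemma 6 it suffices to show $\varrho(x)\ge c(n,v)$.

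Suppose instead that $\varrho(x)=\delta_i\to0$ along a sequence of flows, and put $A_i=\delta_i^{-1/2}$. Starting from $x$, move from the current point $y$ to a point of $B_0(y,A_i\varrho(y))$ where $\varrho<\varrho(y)/2$, as long as there is one. The process ends at a point $x_i$ within distance $2\sqrt{\delta_i}$ of $x$.

Rescale so that $\varrho(x_i)=1$. Then $R\ge-\Lambda_i$ on $[-10,0]$, with $\Lambda_i\to0$. On $B_i=B_0(x_i,A_i)$, the time-zero curvature tends to zero. The injectivity radius there tends to infinity, by the Cheeger–Gromov–Taylor estimate. Also $\mathcal N_{y,0}(1/16)\ge-\epsilon_0/2$ for $y\in B_i$.

We claim that $\mathcal N_{y,t}(1/16)>-\epsilon_0$ on $B_i\times[-5,0]$ for large $i$. If not, then along a subsequence there are $y_i\in B_i$ and a latest time $t_i\in[-5,0)$ with $\mathcal N_{y_i,t_i}(1/16)=-\epsilon_0$. Apply Lemma 6 at $(y_i,t)$ for all $t\in[t_i,0]$. Together with the usual distortion estimate, this bounds the curvature uniformly on $B_0(y_i,c)\times[t_i-c^2,0]$.

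Any smooth limit of these regions has $R\ge0$, and $R=0$ at time zero. By the strong maximum principle, $R\equiv0$ in the limit. Hence $\sup_{[t_i,0]}|R(y_i,\cdot)|\to0$. Lemma 5(iii) now gives
$$\epsilon_0/2\le\mathcal N_{y_i,0}(1/16)-\mathcal N_{y_i,t_i}(1/16)\le o(1),$$
a contradiction. This proves the claim.

By the claim and Lemma 6, the flows pointed at $x_i$ subconverge on $(-5,0]$ to a flow whose final slice is $\mathbb R^n$. Again $R\equiv0$, so $\mathrm{Rc}\equiv0$ and the limit is static. By Lemma 5(iv), $\mathcal N_{x_i,0}(4)\to0$. This contradicts $\varrho(x_i)=1$. ∎

## 4. The soliton defect and a Carleman inequality

In Sections 4 and 5, $g$ is as in Theorem 3, and $t_1\in(-T,0)$ is arbitrary. Estimates hold for large $r$, uniformly in $t\in[t_1,0]$.

**Lemma 7.** *As $r\to\infty$, $g(t)-\hat g$ and all its space-time derivatives tend to zero. For this, $(G_a)$ with any $a>0$ suffices.*

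*Proof.* Along any sequence of base points with $r\to\infty$, the flow subconverges to a complete flow on $(-T,0]$. The limit has bounded curvature on compact time intervals and is Euclidean at time zero. Complete flows of bounded curvature are determined by their final value [K1], so the limit is flat. Thus $|\nabla^k\mathrm{Rm}|\to0$ for each $k$. Now integrate the flow equation from $t=0$. ∎

For a possibly time-dependent vector field $X$, define
$$\theta_{ij}=\nabla_iX_j-g_{ij}-2tR_{ij},\qquad P_{ijk}=\nabla_i\theta_{jk}-\nabla_j\theta_{ik},$$
$$W=\partial_tX,\qquad Y=(\theta,\nabla\theta,W).$$
Our goal is to make $Y$ vanish. Let $D_t=\partial_t+\mathrm{Rc}\,*$ be the metric-compatible (Uhlenbeck) time derivative, and put $\mathcal L=D_t-\frac R2-\Delta$.

**Lemma 8.** *We have*
$$\partial_t\theta_{ij}=\nabla_iW_j+\nabla_kP_{kij}-\nabla_iP_{kjk}+(\mathrm{Rm}*\theta)_{ij},\tag{7}$$
$$|\mathcal LP|\le C(|\mathrm{Rm}|+|\nabla\mathrm{Rm}|)\,|Y|.\tag{8}$$

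*Proof.* Let $\omega=X^\flat$, and let $\Delta_L$ be the Lichnerowicz Laplacian. The expressions
$$\partial_t\nabla_i\omega_j-\nabla_i\partial_t\omega_j\qquad\text{and}\qquad\Delta_L\nabla_i\omega_j-\nabla_i(\Delta\omega_j-R_{jk}\omega_k)$$
both equal $(\nabla_iR_{jl}+\nabla_jR_{il}-\nabla_lR_{ij})\omega_l$. Also $(\partial_t-\Delta_L)(g+2t\mathrm{Rc})=0$. Hence
$$(\partial_t-\Delta_L)\theta=\nabla Z,\qquad Z=W^\flat-\Delta\omega-\mathrm{Rc}(X).\tag{9}$$
We have $\nabla_k\theta_{kj}=\Delta\omega_j-t\nabla_jR$ and $P_{kjk}=R_{jl}X_l+t\nabla_jR$. Therefore
$$Z_j=W_j-\nabla_k\theta_{kj}-P_{kjk}.$$
Substituting this in (9) and commuting derivatives gives (7).

Now differentiate (9) and antisymmetrize in the first two indices. The term $\nabla^2Z$ becomes $\mathrm{Rm}*Z$, so
$$(\partial_t-\Delta)P=\mathrm{Rm}*Z+\mathrm{Rm}*\nabla\theta+\nabla\mathrm{Rm}*\theta .$$
This gives (8). ∎

For a weight $\phi(x,t)$ and a function $\mu(t)$, put $q=\phi_t+|\nabla\phi|^2$ and
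$$\begin{aligned}\Pi&=q_t+2\langle\nabla\phi,\nabla q\rangle-\mu q\\&=\phi_{tt}+4\langle\nabla\phi,\nabla\phi_t\rangle+(4\nabla^2\phi+2\mathrm{Rc})(\nabla\phi,\nabla\phi)-\mu q .\end{aligned}$$
Let $\|\cdot\|$ denote the $L^2$ norm on $\{r\ge r_1\}\times[t_1,0]$.

**Lemma 9.** *Given $\kappa>0$, there are $\delta,r_*,C>0$ with the following property. Suppose $r_1\ge r_*$ and that, for some function $m$, on $\{r\ge r_1\}$*
$$|\mu|\le\kappa^{-1},\quad|\nabla\phi|\le\kappa^{-1}m,\quad4\nabla^2\phi+\mu g\ge\kappa g,\quad\Pi\ge\kappa m^2,\quad1+|\nabla\Delta\phi|\le\delta m.\tag{10}$$
*Let $u$ be a tensor field with compact support in $\{r\ge r_1\}\times[t_1,0]$. Put $v=e^\phi u$ and $E(t)=\int(|\nabla v|^2-q|v|^2)\,dg_t$. Then*
$$\|mv\|^2+\|e^\phi\nabla u\|^2+\|(\Delta+q)v\|^2\le C\big(\|e^\phi\mathcal Lu\|^2+|E(t_1)|+|E(0)|\big).$$

*Proof.* We have $e^\phi\mathcal Lu=\mathcal Av-\mathcal Sv$, where
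$$\mathcal S=\Delta+q,\qquad\mathcal A=D_t-\tfrac R2+2\nabla_{\nabla\phi}+\Delta\phi .$$
For a function $h$ and a compactly supported tensor $w$, on each time slice,
$$2\int h\langle\mathcal Aw,w\rangle=\frac d{dt}\int h|w|^2-\int(h_t+2\langle\nabla\phi,\nabla h\rangle)|w|^2 .$$
Use this with $(h,w)=(q,v)$ and $(h,w)=(1,\nabla v)$, and commute $\nabla$ with $\mathcal A$. This gives
$$-2\int\langle\mathcal Av,\mathcal Sv\rangle=E'+\int\Big(4\nabla^2\phi(\nabla v,\nabla v)+(\Pi+\mu q)|v|^2+\mathcal E\Big),$$
where
$$|\mathcal E|\le C|\mathrm{Rm}||\nabla v|^2+C\big(|\nabla\Delta\phi|+|\nabla\mathrm{Rm}|+|\mathrm{Rm}||\nabla\phi|\big)|v||\nabla v| .$$
Since $E=-\int\langle\mathcal Sv,v\rangle$, we also have $\frac12\int|\mathcal Sv|^2\ge\mu E-\frac{\mu^2}2\int|v|^2$. Therefore
$$\int|e^\phi\mathcal Lu|^2\ge E'+\int\Big(\tfrac12|\mathcal Sv|^2+\kappa|\nabla v|^2+\kappa m^2|v|^2-\tfrac{\mu^2}2|v|^2-|\mathcal E|\Big).$$
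By (10) and Lemma 7, the last two terms are absorbed when $\delta$ is small and $r_*$ is large. Integrate in $t$, and use $e^\phi|\nabla u|\le|\nabla v|+\kappa^{-1}m|v|$. ∎

In each application below, $e^\phi u$ and its derivatives decay fast enough that the inequality extends to $u$ by a cutoff at infinity. We write $\chi(r)$ for a cutoff equal to $0$ for $r\le r_1$ and to $1$ for $r\ge r_1+1$.

We also use the following consequence of the Gagliardo–Nirenberg inequalities on small space-time boxes.

*Interpolation.* Let $\psi$ be $r$ or $r^2$, and let $b(t)>0$ be continuous. Suppose that $e^{b\psi}Z\in L^2$, and that each space-time derivative of $Z$ grows at most polynomially. Then each such derivative is $O(e^{-(b(t)-\delta)\psi})$ for every $\delta>0$.

## 5. Proof of Theorem 3

For $\psi=r$ or $\psi=r^2$, put $\psi_N=\psi/(1+\psi/N)$. This is bounded and increases to $\psi$ as $N\to\infty$. Uniformly in $N$, it satisfies $|\partial_r^k\psi_N|\le C_k\psi_Nr^{-k}$.

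### Step 1. Curvature decay and a first Gaussian rate

Take $X=r\partial_r$, so that $W=0$. By Lemma 7, all derivatives of $\theta$ are $O(r)$. By $(G_a)$, the spatial derivatives of $\theta(0)$ are $O(re^{-ar^2})$.

**Claim.** *Suppose $|\nabla^2\psi_N|+|\nabla^3\psi_N|$ is bounded independently of $N$, on each interval $[t_1,0]$. Then on each such interval all space-time derivatives of $\theta$ are $O(e^{-c\psi})$, for some $c>0$.*

*Proof.* Let
$$b=(t-t_1)+(t-t_1)^2,\qquad m^2=\epsilon\psi_N,\qquad\phi=b\,m^2,\qquad\mu=\frac1{2\max b'} .$$
Since $|\nabla\psi_N|^2\le C\psi_N$, we have $\Pi\ge(\frac32-C\epsilon)m^2$ and $|\nabla^2\phi|\le C\epsilon$. Fix $\epsilon$ small, with $\epsilon b(0)\le a/2$. Then (10) holds, with a fixed $\kappa$, for all large $r_1$ and all $N\ge\psi(r_1)$.

Put $p=n+4$, $u=\chi r^{-p}P$ and $\tilde Y=r^{-p}Y$. Below, $O(1)$ denotes quantities bounded independently of $N$, and $C$ is independent of both $N$ and $r_1$. We have $E(t_1)=O(1)$ because $\phi(t_1)=0$, and $E(0)=O(1)$ by $(G_a)$.

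We have $|q|\le Cm^2$ and $|\nabla m|\le Cm$. So Lemma 9 and interior elliptic estimates on unit balls give
$$\|e^\phi\nabla u\|+\|m^{-1}e^\phi\nabla^2u\|\le C\|e^\phi\mathcal Lu\|+O(1).$$
By (7), $|D_t\tilde Y|\le C(|\tilde Y|+|\nabla u|+|\nabla^2u|)$ for $r\ge r_1+1$. Integrate $\frac d{dt}\int e^{2\phi}|\tilde Y|^2$ over $[t_1,0]$. Since $\phi_t\ge m^2$ and $m$ is large, this gives
$$\|me^\phi\tilde Y\|\le C\big(\|e^\phi\nabla u\|+\|m^{-1}e^\phi\nabla^2u\|\big)+O(1).$$
Finally, (8) and Lemma 7 give $|\mathcal Lu|\le o(1)(|\tilde Y|+|\nabla u|)$ for $r\ge r_1+1$, where $o(1)\to0$ as $r_1\to\infty$.

For large $r_1$, these three estimates yield $\|e^\phi\tilde Y\|=O(1)$. Let $N\to\infty$ and interpolate. This proves the assertion on $[t_2,0]$ for every $t_2>t_1$, and $t_1>-T$ was arbitrary. ∎

By Lemma 7 the claim applies to $\psi=r$. Let $\rho_\lambda$ be the dilation $r\mapsto\lambda r$, and let $g_\lambda(t)=\lambda^{-2}\rho_\lambda^*g(\lambda^2t)$. Then
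$$\lambda\partial_\lambda g_\lambda(t)=\lambda^{-2}\rho_\lambda^*(\theta+\theta^{\mathsf T})(\lambda^2t).$$
On a fixed annulus, and while $\lambda^2t\in[t_1,0]$, the right side decays exponentially in $\lambda$ in every $C^k$ norm. Integrating from $\lambda=1$ bounds $g_\lambda(t)$ in every $C^k$. These metrics are also uniformly equivalent to $\hat g$. Scaling back, and then integrating the flow equation from $t=0$, gives
$$|\nabla^k\mathrm{Rm}|+|\hat\nabla^k(g-\hat g)|\le C_kr^{-2-k}.\tag{11}$$
By (11), the claim now applies to $\psi=r^2$. So all derivatives of $\theta$ are $O(e^{-cr^2})$.

### Step 2. The radial gauge

At each time, let $U$ be the solution tending to zero at infinity of the linear ODE
$$\nabla_{\partial_r}U^\flat=-\theta(\partial_r,\cdot).$$
In a $\hat g$-parallel frame along the rays, the coefficients of this ODE and their angular and time derivatives are $O(r^{-3})$, by (11). So it can be integrated from infinity, and $U$ inherits the Gaussian bounds of $\theta$ up to polynomial factors.

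Replace $X$ by $r\partial_r+U$. The new tensors have three properties:

- $\theta(\partial_r,\cdot)=0$.
- For some $c\in(0,a)$, all space-time derivatives of $Y$ are $O(e^{-cr^2})$.
- $P(0)$ and $\nabla P(0)$ are $O(e^{-a'r^2})$ for every $a'<a$.

The first property gives
$$\nabla_{\partial_r}\theta_{jk}=(\partial_r)^iP_{ijk}-\nabla_j(\partial_r)^i\,\theta_{ik}.$$
Differentiating this identity controls $\nabla_{\partial_r}\nabla\theta$. Contracting (7) with $(\partial_r)^i$ kills its left side, and so controls $\nabla_{\partial_r}W$. Together,
$$|\nabla_{\partial_r}Y|\le C(|\nabla P|+|Y|).\tag{12}$$

Suppose $\phi$ satisfies (10) and $\partial_r\phi\ge\kappa r$. Let $\xi(t)$ be smooth, and suppose $e^\phi Y$ and its derivatives decay rapidly for $t\in\operatorname{supp}\xi$. At such times, the integral of $\operatorname{div}(e^{2\phi}|Y|^2\partial_r)$ over $\{r\ge r_1\}$ is nonpositive. By (12), for large $r_1$ this gives
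$$\|e^\phi\xi Y\|\le\|e^\phi\xi\nabla P\| .$$
Apply Lemma 9 to $u=\chi\xi P$, and absorb the term coming from (8). For $r_1$ large, depending on $\kappa$ but not otherwise on $\phi$, we obtain
$$\|e^\phi\xi Y\|\le C\Big(\|e^\phi\xi'P\|+\max_{r_1\le r\le r_1+1}e^\phi+|E(t_1)|^{1/2}+|E(0)|^{1/2}\Big).\tag{13}$$
Here $C$ depends on $\kappa$, $r_1$ and $\xi$, but not otherwise on $\phi$.

### Step 3. The decay rate is infinite before time $-1/(4a)$

Call $b(t)$ a *decay rate* if all derivatives of $Y$ are $O(e^{-(b(t)-\delta)r^2})$ for every $\delta>0$.

**Claim.** *Let $w$ be smooth on $[t_1,0]$, with $w,w',w'''>0$. If $b=w'/(8w)$ satisfies $b(t_1)<c$ and $b(0)<a$, then $b$ is a decay rate.*

*Proof.* For $\sigma\ge0$ put $b_\sigma=w'/(8(w+\sigma))$. Then $0<b_\sigma\le b$, and direct differentiation gives
$$b_\sigma''+24b_\sigma b_\sigma'+64b_\sigma^3=\frac{w'''}{8(w+\sigma)}>0.\tag{14}$$
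Choose $\sigma_1$ so large that $b_{\sigma_1}<c$. Then $b_{\sigma_1}$ is a decay rate.

Suppose $b_{\sigma'}$ is a decay rate, $0\le\sigma<\sigma'\le\sigma_1$, and $\|b_\sigma-b_{\sigma'}\|_{C^2}\le\epsilon$. With $\psi=r^2$, take
$$\phi=(b_{\sigma'}-\epsilon)r^2+(b_\sigma-b_{\sigma'}+\epsilon)\psi_N,\qquad m=r,\qquad\mu=\gamma-8b_\sigma .$$
By (11), uniformly in $N$ and $\sigma$,
$$4\nabla^2\phi+\mu g=\gamma g+O(\epsilon+r^{-2}),\qquad\partial_r\phi=(2b_\sigma+O(\epsilon))r,\qquad|\nabla\Delta\phi|\le C/r,$$
$$r^{-2}\Pi=b_\sigma''+24b_\sigma b'_\sigma+64b_\sigma^3+O(\gamma+\epsilon+r^{-2}).$$
Fix $\gamma>0$ small, then $\epsilon$ small, then $r_1$ large. By (14), the conditions (10) and $\partial_r\phi\ge\kappa r$ hold, with all choices independent of $\sigma$, $\sigma'$ and $N$.

Since $\psi_N$ is bounded and $b_{\sigma'}$ is a decay rate, $e^\phi Y$ decays rapidly. So (13) applies with $\xi=1$. Its right side is bounded independently of $N$, because $\phi\le b_\sigma r^2$, $b_\sigma(t_1)<c$ and $b_\sigma(0)<a$. Letting $N\to\infty$ gives $e^{b_\sigma r^2}Y\in L^2$. By interpolation, $b_\sigma$ is a decay rate. Finitely many such steps lead from $\sigma_1$ to $0$. ∎

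Let $t_1<t_*<-1/(4a)$. For small $\delta>0$, put $t_0=t_*-\delta$ and
$$w_0=\delta^2+(t-t_0)_+^2 .$$
The function $w_0'/(8w_0)$ vanishes at $t_1$ and equals $1/(8\delta)$ at $t_*$. At $t=0$ it is less than $1/(4|t_0|)$, which is less than $a$. This is where the threshold enters.

The derivative $w_0'$ is nonnegative and convex. So mollifying $w_0$ and adding a small positive multiple of $e^t$ gives a function $w$ as in the claim, arbitrarily $C^1$-close to $w_0$. Thus there is a decay rate exceeding $1/(16\delta)$ near $t_*$.

Since $\delta$ is arbitrary, $Y$ and its derivatives decay faster than every Gaussian, uniformly on compact subintervals of $(t_1,-1/(4a))$.

### Step 4. Vanishing

Choose $t_1<\min I$. Choose a smooth function $1\le\eta(t)\le2$ which equals $2$ on $I$, with $\eta-1$ compactly supported in $(t_1,-1/(4a))$. Choose $\xi\in C_c^\infty((t_1,-1/(4a)))$ equal to $1$ near $\operatorname{supp}(\eta-1)$. For $\rho\ge1$, set
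$$l=r-\log r,\qquad m=l+\rho\eta(t),\qquad\phi=\Gamma m^2,\qquad\mu=0 .$$
By (11),
$$\nabla^2l=r^{-2}dr^2+(r^{-1}-r^{-2})(\hat g-dr^2)+O(r^{-3})\ge\frac1{2r}(\hat g-dr^2).$$
Since $m\ge\max(r/2,\rho)$, we get, uniformly in $\rho$,
$$\nabla^2\phi\ge c_1\Gamma g,\qquad\Pi\ge(c_1\Gamma^3-C\Gamma^2-C\Gamma)m^2,\qquad|\nabla\Delta\phi|\le C\Gamma mr^{-2}.$$
Fix $\Gamma$ large, and then $r_1$ large. By Step 3, (13) applies for every $\rho$, and its $E$ terms vanish.

On $\operatorname{supp}\xi'$ we have $\phi\le2\Gamma r^2+2\Gamma\rho^2$. Using Step 3 again,
$$e^{\Gamma(l(r_1+2)+2\rho)^2}\,\|Y\|_{L^2(\{r\ge r_1+2\}\times I)}\le Ce^{2\Gamma\rho^2}+Ce^{\Gamma(l(r_1+1)+2\rho)^2}.$$
Let $\rho\to\infty$. Then $\theta=0$ and $\partial_tX=0$ on $\{r\ge r_1+2\}\times I$. This proves Theorem 3. ∎

## 6. Proof of Theorem 1

Assume $(G_a)$ with $a>1/(4T)$. In case (a) this holds for every such $a$. The flow extends smoothly to $V\times[-T,0]$.

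**Bounded curvature on the end.** Let $\epsilon$ be given by Theorem 2, with $v$ equal to half the volume of the Euclidean unit ball. Take $\rho^2=T/2$. If $r(x)$ is large, Theorem 2 applies at $(x,t)$ for all $t<0$ sufficiently close to $0$, depending on $x$. Letting $t\nearrow0$ gives $|\mathrm{Rm}|(x,\cdot)\le(\epsilon\rho)^{-2}$ on $[-(\epsilon\rho)^2,0]$. Hence
$$t_*=\inf\{t>-T:\ |\mathrm{Rm}|\text{ is bounded on }\{r\ge r_0+1\}\times[t,0]\}<0 .$$

Suppose $t_*>-T$. Put $\rho^2=t_*+T$, and choose $t\in(t_*,0)$ with $t-(\epsilon\rho)^2<t_*$. By Lemma 7, used on $(t_*,0]$, Theorem 2 applies at $(x,t)$ whenever $r(x)$ is large. This bounds the curvature back to time $t-(\epsilon\rho)^2$, a contradiction. So $t_*=-T$, and Theorem 3 applies on $\{r>r_0+1\}$.

**Extension to $M$.** We follow [K3]. Fix $I$ as in Theorem 3 and $t\in I$. The metric $g(t)$ is real-analytic [K2]. On a simply connected analytic manifold, a gradient soliton structure on a connected open set extends to the whole manifold [K3, Theorem 7.1]. So the lift of $X$ to one component of the preimage of $\{r>r_I\}$ extends to a solution $\tilde X$ of (1), at time $t$, on the universal cover.

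We show that $\tilde X$ descends. If $M$ is flat, then its Euclidean volume growth forces $M=\mathbb R^n$, and there is nothing to prove. Otherwise $R>0$, by [Ch] and the strong maximum principle.

For a deck transformation $\gamma$, the field $\gamma_*\tilde X-\tilde X$ is parallel. Suppose it is nonzero. Then through each point of $M$ passes a complete unit-speed geodesic $c$ along which $R$ is constant and $\mathrm{Rc}(\dot c,\dot c)=0$. Since $0<R\to0$ on the end, such a geodesic starting far enough out stays in a compact subset of $\{r>r_I\}$. But (1) gives $\frac d{ds}\langle X,\dot c\rangle=1$, a contradiction. So $\tilde X$ descends.

We now have a solution $X(t)$ of (1) on $M$ for each $t\in I$. Along paths leaving the end, (1) is a linear ODE, so $X(t)$ is smooth in $t$. By (7), $\partial_tX$ is parallel. It vanishes on the end, and hence everywhere.

Two solutions of (1) with $X-r\partial_r\to0$ differ by a parallel field tending to zero, so they agree. Thus $X$ is independent of $I$ and of $a$. By continuity, (1) holds on $[-T,-1/(4a)]$. This proves the first assertion of (b).

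**Proof of (a).** Let $a\to\infty$. Then (1) holds on $[-T,0)$. Letting $t\nearrow0$ on $V$ gives $\hat\nabla(X-r\partial_r)=0$. Hence $X=r\partial_r$ on $V$.

**The rest of (b).** If $M$ has one end, then the complement of $\{r>r_0+1\}$ is compact. So under either additional hypothesis the soliton has bounded curvature. It is noncollapsed [CN], and therefore has positive injectivity radius.

Suppose $g$ agrees with the self-similar flow of this soliton on $[-T,t_2]$, where $-T<t_2<0$. By Lemma 5(iv) there is a small $\tau$ with $\mathcal N_{x,t_2}(\tau)\ge-\epsilon_0/2$ for all $x$. As long as $\mathcal N_{x,t}(\tau)\ge-\epsilon_0$, Lemmas 6 and 5(iii) give
$$|\mathrm{Rm}|(x,t)\le C/\tau,\qquad\partial_t\mathcal N_{x,t}(\tau)\ge-C/\tau .$$
So the curvature stays bounded for a short time after $t_2$. Uniqueness for complete flows of bounded curvature [CZ] then extends the agreement past $t_2$. (One could instead quote [HP1, Corollary 1.2].) Hence the two flows agree on $[-T,0)$.

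**Proof of (c).** Let $g(-T)$ be a nonflat, compactly supported perturbation of the Euclidean metric. Take it so small that Shi's solution exists on $[-T,0]$ with bounded curvature. All curvature derivatives are then bounded too. The metric $g(-T)$ is not a soliton, since solitons are analytic and it is flat on an open set.

We have $\Box|\mathrm{Rm}|\le C|\mathrm{Rm}|$ wherever $\mathrm{Rm}\neq0$. The barrier $e^{C't-r}$ and interpolation show that $g(t)$ tends to the Euclidean metric exponentially as $r\to\infty$, with all derivatives. For $0<\delta<1$, the function
$$h=\exp\Big(Ct-\frac{(1-\delta)r^2}{4(t+T+\delta)}\Big)$$
therefore satisfies $\Box h\ge Ch$ for large $r$. By the maximum principle, $|\mathrm{Rm}|\le C_\delta h$. Interpolating and integrating the flow equation from $-T$ gives $(G_a)$ for every $a<1/(4T)$. ∎
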